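\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{A Morse-Theoretic Form of Gromov's Betti Number Theorem\\ and its Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Gromov's Betti number theorem holds for Morse numbers:
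every closed $n$-manifold with sectional curvature at least $-1$ and
diameter at most $D$ carries a Morse function with at most
$n^{O(n^2)}e^{(n-1)D}$ critical points. No assumption is made on the
volume or on the fundamental group. In particular, a closed $n$-manifold
of nonnegative curvature can be built from $\exp(O(n^2\log n))$ handles.
To our knowledge no bound on the number of handles was known, and the
best bound on the total Betti number was Abresch's $\exp(O(n^3))$.
The Morse function is a sum of $3n$ entropy-regularized minima of local
functions. As a further application, every closed nonnegatively curved
$n$-manifold embeds in Euclidean space with distortion $O(n^{7/2})$.
\end{abstract}
\tableofcontents

\section{Introduction}

How many handles does it take to build a closed manifold of nonnegative
curvature? Write $\mu(M)$ for the \emph{Morse number} of a closed
manifold $M$, the least number of critical points of a Morse function
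on $M$. It is also the least number of handles in a handle
decomposition, and it is at least the total Betti number over any field
$\mathbb F$. In 1981 Gromov~\cite{Gromov} proved that a closed
$n$-manifold with nonnegative sectional curvature satisfies
\begin{equation}\label{eq:gromov}
 \sum_i b_i(M;\mathbb F)\leq C(n).
\end{equation}
He also obtained a bound $C(n,D)$ when the curvature is at least $-1$
and the diameter is at most $D$. His $C(n)$ is doubly exponential in
$n$. Abresch~\cite{Abresch} lowered it in 1987 to $\exp(O(n^3))$, which
is the best bound that we know of. We prove that
\[
 \sum_i b_i(M;\mathbb F)\leq\mu(M)\leq\exp(O(n^2\log n)).
\]

\paragraph{Notation.}
Manifolds are smooth and connected, of dimension $n\geq2$. The distance
between $x$ and $y$ is $|xy|=d_y(x)$, and $B(x,r)$ is an open ball.
For quadratic forms, $A\preceq A'$ means that $A'-A$ is positive
semidefinite; a number $\lambda$ stands for $\lambda$ times the metric.
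A function $h$ is \emph{$\lambda$-concave} if
$h(\gamma(s))-\lambda s^2/2$ is concave for every unit-speed geodesic
$\gamma$ in its domain. The letter $C$ denotes absolute constants, whose
value may change from line to line.

\paragraph{}
The proofs of \eqref{eq:gromov} use critical points of distance
functions, but they do not count these points. They estimate the ranks
of maps between the homology groups of nested balls. Weiss~\cite{Weiss}
strengthened the conclusion by showing that $M$ is dominated by a CW
complex with a bounded number of cells. Neither kind of statement
provides a handle decomposition. A homotopy $4$-sphere, for instance,
has the homotopy type of a complex with two cells, and this gives no
known bound on its number of handles. These arguments therefore leave
the following question open.

\begin{question}\label{q:main}
Is $\mu(M)$ bounded in terms of $n$ and $D$ for all closed
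$n$-manifolds with $\sec\geq-1$ and $\diam M\leq D$? In particular, is
it bounded in terms of $n$ when $\sec\geq0$?
\end{question}

The answer is yes.

\begin{theorem}[Morse bound]\label{thm:main}
Let $M$ be a closed Riemannian $n$-manifold with $\sec\geq-1$ that is
covered by $N$ balls of radius $1/2$. Then
\[
 \mu(M)\leq N\,n^{Cn^2}.
\]
\end{theorem}

\begin{remark}
Linear growth in $N$ is necessary, as one sees from the finite covers
of a hyperbolic surface multiplied by a fixed flat torus. Sectional
curvature cannot be replaced by Ricci curvature, because
\eqref{eq:gromov} already fails in that setting~\cite{ShaYang}.
\end{remark}

\paragraph{Idea of proof of Theorem~\ref{thm:main}.}
We borrow the soft maximum with which Frick, Hosseini, Myzelev, Narnapatti, and
Vasileuski~\cite{FHMNV} design the Morse function for their topological
Figiel--Lindenstrauss--Milman theorem. They merge a very large family of
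constraints into one soft maximum, bound its Hessian from one side by
means of the Gibbs distribution, and offset the positive part of the
Hessian by a concave correction.

A lower curvature bound is a one-sided Hessian bound for distance
functions, and a soft minimum inherits such a bound however many terms
it has. We use this to glue local functions into $3n$ soft minima
$f_1,\ldots,f_{3n}$, each with Hessian at most $4$. Their sum $f$
depends on a parameter $t$ in a cube. The local functions are built from
charts, chosen so that any two nearby points are told apart at one of
the $3n$ levels.

In~\cite{FHMNV}, a count of eigenvalues
bounds the \emph{dimensions} of the cells. We need to bound their
\emph{number}, and we compare determinants instead. At a critical point
$p$ we apply a concave correction centered at $p$, strong enough to turn
$p$ into a local maximum. Moving the center of the correction has the
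same effect as translating $t$. This yields a map from pairs $(p,t)$ to
the parameter space which does not decrease volume, and which is
injective on each of $Nn^{Cn^2}$ classes of pairs. Averaging over $t$
gives the theorem.

\subsection{Betti numbers and handles}

\begin{corollary}[Bounded diameter]\label{cor:diam}
A closed $n$-manifold with $\sec\geq-1$ and diameter at most $D$ has a
handle decomposition with at most $n^{Cn^2}e^{(n-1)D}$ handles. It is
homotopy equivalent to a CW complex with at most this many cells.
\end{corollary}

\begin{corollary}[Nonnegative curvature]\label{cor:nonneg}
A complete $n$-manifold with $\sec\geq0$, compact or not, carries a
proper Morse function that is bounded below and has at most $n^{Cn^2}$
critical points. Hence
$\sum_i b_i(M;\mathbb F)\leq n^{Cn^2}$ for every field $\mathbb F$.
\end{corollary}

Gromov~\cite{Gromov} suggested that the best constant in
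\eqref{eq:gromov} is $2^n$, the value for the torus. We do not reach a
bound of this order. We have also made no attempt to optimize $C$, and
the improvement on Abresch's Betti number bound is for large $n$.

\subsection{Other applications}

\paragraph{Euclidean distortion.}
The \emph{distortion} of an embedding of metric spaces is the product of
its Lipschitz constant and that of its inverse.
Eriksson-Bique~\cite{EB} embedded flat manifolds and orbifolds in
Euclidean space with distortion depending only on the dimension, and
Zolotov~\cite{Zolotov} extended this to nonnegatively curved Alexandrov
spaces. Their arguments give bounds that grow at least exponentially
with $n$. Our charts give a polynomial bound.

\begin{theorem}[Polynomial distortion]\label{thm:embed}
Every closed Riemannian $n$-manifold with $\sec\geq0$ embeds in a
Euclidean space with distortion at most $Cn^{7/2}$.
\end{theorem}

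Some power of $n$ is needed: Khot and Naor~\cite{KN} found flat
$n$-tori that require distortion $\Omega(\sqrt n)$.

\subsection{Historical context}

\paragraph{Bounded topology.}
Gromov's proof rests on the critical point theory of Grove and
Shiohama~\cite{GS}; see~\cite{Cheeger} for an exposition
and~\cite{Wilking} for a survey. Some cases of Question~\ref{q:main}
follow from earlier work. For simply connected manifolds of dimension at
least six, the Morse number is determined by integral
homology~\cite{Smale}, so \eqref{eq:gromov} bounds it. If the volume is
also bounded below, there are only finitely many diffeomorphism types;
see~\cite{GPW} and, for dimension four, \cite{PW}.
Theorem~\ref{thm:main} allows arbitrary collapse and arbitrary
fundamental groups, in every dimension.

\paragraph{Sources of the method.}
Besides the soft maximum of~\cite{FHMNV}, the proof borrows several older ideas.
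Lemma~\ref{lem:chain} is a variant of Gromov's bound on sequences of
critical points at rapidly changing distances. An induction over
configurations of a similar kind underlies Zolotov's embedding
theorem~\cite{Zolotov}. Perelman~\cite{Perelman} produced strictly
concave functions by composing distance functions with concave
functions. The translation in Section~\ref{sec:shift} is a version of
Minty's parametrization of monotone graphs~\cite{Minty}. Counting
critical points on average over a family goes back to Chern and
Lashof~\cite{CL}. The embedding in Theorem~\ref{thm:embed} is assembled
from bump functions in the manner of Assouad~\cite{Assouad}.

\paragraph{Organization of the paper.}
Section~\ref{sec:charts} constructs the charts.
Section~\ref{sec:morse} defines the Morse function and counts its
critical points. Section~\ref{sec:apps} proves the two corollaries and
Theorem~\ref{thm:embed}.

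\section{Charts at few scales}\label{sec:charts}

In Sections~\ref{sec:charts} and~\ref{sec:morse}, $M$ is a closed
Riemannian $n$-manifold with $\sec\geq-1$, and
\[
 m=3n,\qquad \eps=\frac1{100n}.
\]

\subsection{Preliminary lemmas}

The first lemma collects standard consequences of Hessian comparison,
the first variation formula, and the Bishop--Gromov inequality;
see~\cite{Petersen}. We have used $\coth s\leq1+1/s$.

\begin{lemma}[Comparison]\label{lem:comparison}
Let $y\in M$ and $s>0$.
\begin{enumerate}
\item The function $d_y$ is $(1+1/s)$-concave on $\{d_y>s\}$, and
$d_y^2$ is $2(1+s)$-concave on $B(y,s)$.
\item Let $w$ be the initial unit vector of a shortest geodesic from
$p\neq y$ to $y$. The one-sided derivative of $d_y$ at $p$ in a unit
direction $v$ is at most $-\langle v,w\rangle$.
\item If $s\leq R\leq2$, a closed ball of radius $R$ contains at most
$(CR/s)^n$ points with pairwise distances at least $s$.
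\end{enumerate}
\end{lemma}

We smooth distance functions by the Riemannian convolution of Greene and
Wu~\cite{GW1,GW2}.

\begin{lemma}[Smoothing]\label{lem:smoothing}
Let $h$ be locally $\ell$-Lipschitz and $\lambda$-concave on an open set
$U\subseteq M$. For every compact $E\subseteq U$ and every $\zeta>0$
there is a smooth function $\tilde h$ near $E$ such that, on $E$,
\[
 |\tilde h-h|\leq\zeta,\qquad |\nabla\tilde h|\leq\ell+\zeta,\qquad
 \Hess\tilde h\preceq\lambda+\zeta.
\]
\end{lemma}

The next lemma is the soft-maximum computation of
\cite[Section~2.2]{FHMNV}, with the sign reversed and with nonlinear
terms. Let $H(q)=-\sum_cq_c\log q_c$ be the entropy of a probability
vector $q$.

\begin{lemma}[Soft minimum]\label{lem:soft}
Let $(\varphi_c)$ be a finite family of smooth functions on $M$, let
$b>0$, and put
\[
 f=-b\log\sum_ce^{-\varphi_c/b},\qquad
 q_c(x)=e^{(f(x)-\varphi_c(x))/b}.
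\]
Then $df=\sum_cq_c\,d\varphi_c$ and
$\Hess f\preceq\sum_cq_c\Hess\varphi_c$. Moreover, every probability
vector $\pi$ satisfies
\begin{equation}\label{eq:gibbs}
 f(x)\leq\sum_c\pi_c\varphi_c(x)-bH(\pi),
\end{equation}
with equality for the Gibbs distribution $\pi=q(x)$.
\end{lemma}

\begin{proof}
Differentiation gives the formula for $df$, and shows that
$\sum_cq_c\Hess\varphi_c-\Hess f$ is $1/b$ times the covariance of
$d\varphi_c$ under $q$. The right side of \eqref{eq:gibbs} minus the
left side is $b\sum_c\pi_c\log(\pi_c/q_c(x))\geq0$.
\end{proof}

\subsection{The chain bound}

A \emph{chain of length $j\geq1$} is a sequence of pairs
$(x_1,y_1),\ldots,(x_j,y_j)$ of points of $M$, with distances
$u_l=|x_ly_l|\in(0,1]$, such that
\begin{align}
 |x_{l-1}x_l|,\ |x_{l-1}y_l|&\leq\eps u_{l-1}
   &&(2\leq l\leq j),\label{eq:nested}\\
 \bigl||y_ix_l|-|y_iy_l|\bigr|&\leq\eps u_l
   &&(1\leq i<l\leq j).\label{eq:unseen}
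\end{align}
Thus each pair is much smaller than the previous one, and the earlier
distance functions $d_{y_i}$ barely distinguish its two points. The
\emph{terminal ball} of the chain is the closed ball of radius
$\eps u_j$ about $x_j$.

By \eqref{eq:nested} we have $u_l\leq2\eps u_{l-1}$. Every point $z$ of
the terminal ball therefore satisfies
\begin{equation}\label{eq:terminal}
 |zx_i|\leq\eps(u_i+\cdots+u_j)\leq2\eps u_i\qquad(i\leq j).
\end{equation}
Also, by Lemma~\ref{lem:comparison},
\begin{equation}\label{eq:concave}
 d_{y_i}\text{ is $(3/u_i)$-concave on }B(x_i,u_i/2).
\end{equation}

\begin{lemma}[Chain bound]\label{lem:chain}
Every chain has length less than $m$.
\end{lemma}

\begin{proof}
Take a chain of length $j$. Put $p=x_j$ and $\ell_l=|py_l|$, and let
$v_l$ be the initial unit vector of a shortest geodesic from $p$ to
$y_l$. By \eqref{eq:terminal}, $|\ell_l-u_l|\leq2\eps u_l$.

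Fix $i<l$. Then $\ell_l\leq3\eps u_i$, so the geodesic from $p$ to $y_l$
stays in $B(x_i,u_i/2)$. We estimate $|y_iy_l|$ from below by
\eqref{eq:unseen} and \eqref{eq:terminal}, and from above by
\eqref{eq:concave} and Lemma~\ref{lem:comparison}(2):
\[
 \ell_i-3\eps u_l\leq|y_iy_l|
 \leq\ell_i-\ell_l\langle v_i,v_l\rangle+\frac{3\ell_l^2}{2u_i}.
\]
It follows that $\langle v_i,v_l\rangle\leq\beta$, where $\beta=8\eps$.

Let $G$ be the Gram matrix of $v_1,\ldots,v_j$. It has trace $j$ and
rank at most $n$, so $\sum_{i,l}G_{il}^2\geq j^2/n$. The sum of its
entries is nonnegative. The product $(G_{il}+1)(G_{il}-\beta)$ is
nonpositive for $i\neq l$ and is at most $2$ for $i=l$. Hence
\[
 \frac{j^2}{n}-\beta j^2\leq\sum_{i,l}(G_{il}+1)(G_{il}-\beta)\leq2j.
\]
Since $\beta=0.08/n$, this gives $j<3n$.
\end{proof}

\subsection{Construction of the charts}

\begin{proposition}[Charts]\label{prop:charts}
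There are a number $r_*>0$, $\frac1{10}$-Lipschitz functions
$r_1,\ldots,r_m\colon M\to[r_*,\eps/10]$, and smooth maps
\[
 \Psi_{j,c}\colon B(c,r_j(c))\to\R^m,\qquad \Psi_{j,c}(c)=0
 \qquad(1\leq j\leq m,\ c\in M),
\]
with the following properties.
\begin{enumerate}
\item Each component of $\Psi_{j,c}$ has gradient of norm at most $2$
and Hessian $\preceq1/r_j(c)$.
\item $|d\Psi_{m,c}(v)|\geq|v|/2$ for all tangent vectors $v$.
\item If $0<u=|xx'|\leq1$, there is an index $j$ such that
$r_j(x),r_j(x')\geq\eps u/10$ and
\[
 |\Psi_{j,c}(x)-\Psi_{j,c}(x')|\geq\eps u/2
\]
for every $c$ with $x,x'\in B(c,r_j(c))$.
\end{enumerate}
\end{proposition}

We call $j$ the \emph{level}. The maps $\Psi_{j,c}$ need not be
injective. The number $r_*$ depends on $M$, but it will not enter any
bound.

\begin{proof}
By compactness we can choose $r_*\leq\eps/10$ so small that normal
coordinates on every ball of radius $r_*$ have gradients of norm at most
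$2$, have Hessians $\preceq1/r_*$, and shrink distances and tangent
vectors by a factor of at most $2$. Define
\[
 \rho_j(x)=\sup\bigl(\eps u_j-|xx_j|\bigr),\qquad
 r_j(x)=\max\{\rho_j(x)/10,\ r_*\},
\]
where the supremum is over all chains of length $j$, and is $-\infty$ if
there are none. Each $r_j$ is $\frac1{10}$-Lipschitz and takes values in
$[r_*,\eps/10]$. Lemma~\ref{lem:chain} gives $r_m\equiv r_*$.

\paragraph{The maps.}
Fix $j$ and $c$, and put $r=r_j(c)$. If $r=r_*$, let $\Psi_{j,c}$
consist of normal coordinates at $c$, followed by zeros. This gives (2).

If $r>r_*$, then $\rho_j(c)=10r$, and we choose a chain of length $j$
with $\eps u_j-|cx_j|>2r$. Its terminal ball contains $B(c,2r)$. By
\eqref{eq:terminal} and \eqref{eq:concave}, the functions
$d_{y_1},\ldots,d_{y_j}$ are $(3/u_j)$-concave there, and $3/u_j<1/r$.
Use Lemma~\ref{lem:smoothing} to smooth them on $B(c,r)$, with uniform
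error at most $\eps r_*/4$, so that the bounds in (1) hold. Subtract
their values at $c$ and append $m-j$ zeros. The result is $\Psi_{j,c}$.

\paragraph{Separation of pairs.}
It remains to prove (3). If $u<r_*$, take $j=m$. Otherwise let $j$ be
the largest index with
\[
 \rho_j(x)\geq\eps u\quad\text{and}\quad\rho_j(x')\geq\eps u.
\]
It exists because $(x,x')$ and $(x',x)$ are chains of length one.
Clearly $r_j(x),r_j(x')\geq\eps u/10$.

Let $x,x'\in B(c,r_j(c))$. If $r_j(c)=r_*$, the required inequality
holds by the choice of $r_*$. If $r_j(c)>r_*$, both points lie in the
terminal ball of the chain used for $\Psi_{j,c}$. Suppose that
$\bigl||y_ix|-|y_ix'|\bigr|\leq\eps u$ for all $i\leq j$. Then appending
$(x,x')$ gives a chain of length $j+1$, and so does appending $(x',x)$.
Thus $\rho_{j+1}(x),\rho_{j+1}(x')\geq\eps u$, contrary to the choice of
$j$. So the values of some $d_{y_i}$ at $x$ and $x'$ differ by more than
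$\eps u$. After smoothing they differ by at least
$\eps u-\eps r_*/2\geq\eps u/2$.
\end{proof}

\section{The Morse bound}\label{sec:morse}

We use four more constants, all of polynomial size in $n$:
\[
 W=\frac{20}{\eps},\qquad \delta=\frac1{100m},\qquad
 K=\frac{32m(n+2)}{\eps^2},\qquad \sigma=\frac{\delta}{5Km}.
\]

\subsection{Construction of the function}\label{sec:function}

\paragraph{Sites and colors.}
For each level $j$, choose a maximal set $S_j\subseteq M$ such that
\[
 |cc'|\geq\frac{r_j(c)+r_j(c')}{20}
 \qquad\text{for all distinct }c,c'\in S_j.
\]
It is finite because $r_j\geq r_*$. Its elements are called
\emph{sites}, and sites of different levels are regarded as distinct.
For $c\in S_j$ write
\[
 r_c=r_j(c),\qquad B_c=B(c,r_c),\qquad \Psi_c=\Psi_{j,c},\qquad
 \psi_c=\Psi_c/r_c.
\]
The components of $\psi_c$ take values in $[-2,2]$. By maximality and
the Lipschitz bound on $r_j$,
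\begin{equation}\label{eq:dense}
 \text{for every $x\in M$ there is $c\in S_j$ with }|xc|\leq r_c/9.
\end{equation}

List $S_j$ in order of nonincreasing radius. Give each site $c$ a color
$\kappa(c)$ that differs from the colors of all earlier sites within
distance $Wr_c$ of it. Those earlier sites are $(r_c/10)$-separated, and
$Wr_c\leq2$. By Lemma~\ref{lem:comparison}(3), a palette of
$\chi\leq(Cn)^n$ colors suffices.

\begin{lemma}[Sites of one color]\label{lem:color}
Let $c\neq c'$ be sites of level $j$ with the same color. Let
$x\in B_c$, $x'\in B_{c'}$, and $u=|xx'|$. Then
\[
 \max\{r_c,r_{c'}\}\leq u/7,\qquad
 \min\{r_j(x),r_j(x')\}<\eps u/10.
\]
In particular, $B_c$ and $B_{c'}$ are disjoint.
\end{lemma}

\begin{proof}
Assume $r_c\leq r_{c'}$. Then $|cc'|>Wr_c$, and so
$r_{c'}\leq r_c+|cc'|/10\leq|cc'|/9$. Hence
$u\geq\frac79|cc'|\geq7r_{c'}$. Finally,
$r_j(x)\leq\frac{11}{10}r_c<2u/W=\eps u/10$.
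\end{proof}

\paragraph{Local functions.}
A parameter $t$ consists of one \emph{block}
$(t^0_{j,\kappa},t^1_{j,\kappa})\in\R\times\R^m$ for each level $j$ and
each color $\kappa$. Let $\Omega$ be the open cube on which all
coordinates lie in $(0,\delta)$.

Lemmas~\ref{lem:comparison} and~\ref{lem:smoothing} give a smooth
function $D_c$ on $B_c$ with $|D_c-d_c^2/r_c^2|\leq0.01$ and
$\Hess D_c\preceq3/r_c^2$. For $c\in S_j$ and $x\in B_c$, put
\[
 h_c(x,t)=D_c(x)-\tfrac14+t^0_{j,\kappa(c)}
          +\langle t^1_{j,\kappa(c)},\psi_c(x)\rangle.
\]
Since $\delta(1+2m)\leq0.03$, the following hold for $t,t'\in\Omega$:
\begin{equation}\label{eq:h}
\begin{gathered}
 h_c(x,t)<0\ \text{ if }|xc|\leq r_c/9,\qquad
 h_c(x,t)>\tfrac12\ \text{ if }|xc|\geq0.9\,r_c,\\
 |h_c(x,t)-h_c(x,t')|\leq0.03.
\end{gathered}
\end{equation}
Hessians will always be taken in $x$. The coordinates of $t\in\Omega$
are positive, so Proposition~\ref{prop:charts}(1) gives
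$\Hess h_c\preceq(3+m\delta)/r_c^2\leq4/r_c^2$.

Fix a smooth, concave, nondecreasing function $\eta\colon\R\to\R$ that
is the identity on $(-\infty,1/4]$ and is constant on $[1/2,\infty)$.
Set $\varphi_c=r_c^2\,\eta(h_c)$ on $B_c$, and
$\varphi_c=r_c^2\,\eta(1/2)$ elsewhere. By \eqref{eq:h} this function is
smooth on $M\times\Omega$. Since $\eta''\leq0$ and $0\leq\eta'\leq1$,
\begin{equation}\label{eq:phi}
 \Hess\varphi_c\preceq4\qquad\text{on all of }M.
\end{equation}

The \emph{leading site} of level $j$ at $(x,t)$ is the site $c\in S_j$
that minimizes $\varphi_c(x,t)$, with ties broken by a fixed order. By
\eqref{eq:dense} and \eqref{eq:h} the minimum is negative. Every
minimizing site $c$ therefore satisfies
\begin{equation}\label{eq:leading}
 x\in B_c\qquad\text{and}\qquad h_c(x,t)<0.
\end{equation}

\paragraph{Gluing.}
For a number $b>0$ to be chosen, define
\[
 f_j=-b\log\sum_{c\in S_j}e^{-\varphi_c/b},\qquad
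 f=f_1+\cdots+f_m.
\]
Let $q_c=e^{(f_j-\varphi_c)/b}$, for $c\in S_j$, be the Gibbs weights.
They sum to one on each level. Lemma~\ref{lem:soft} and \eqref{eq:phi}
give
\begin{equation}\label{eq:hess}
 \Hess f\preceq4m.
\end{equation}
This bound does not depend on $b$ or on the number of sites.

\begin{lemma}[Weight of the leading site]\label{lem:weight}
There are $b>0$ and an open set $T\subseteq\Omega$ with
$\vol T\geq\frac12\vol\Omega$ such that, at every $(x,t)\in M\times T$,
the leading site of each level has Gibbs weight at least $1/(n+2)$.
\end{lemma}

\begin{proof}
Suppose that $n+2$ sites of level $j$ attain the minimum at $(x,t)$,
with common value $v$. By \eqref{eq:leading} and Lemma~\ref{lem:color}
they have different colors, and each satisfies $r_c^2h_c(x,t)=v$. Fix
all coordinates of $t$ other than the $n+2$ numbers
$t^0_{j,\kappa(c)}$. The equations express these numbers as smooth
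functions of $(x,v)$, which ranges over a manifold of dimension $n+1$.
By Fubini's theorem, the parameters $t$ for which such a tie occurs
somewhere form a null set.

Let $\gamma(t)$ be the minimum, over $j$ and $x$, of the gap between the
smallest and the $(n+2)$nd smallest of the numbers $\varphi_c(x,t)$,
$c\in S_j$. For a level with fewer than $n+2$ sites, take the gap to
be $1$. The function $\gamma$ is continuous, and it is positive almost
everywhere because $M$ is compact. Choose $\tau>0$ such that
$T=\{\gamma>\tau\}$ has at least half the volume of $\Omega$, and put
$b=\tau/\log(1+\sum_j|S_j|)$. On $M\times T$, the reciprocal of the
leading weight of level $j$ is at most
$n+1+|S_j|e^{-\tau/b}\leq n+2$.
\end{proof}

We fix this $b$ and this $T$.

\subsection{The concave correction}\label{sec:shift}

\paragraph{Labels.}
Fix a cover of $M$ by $N$ balls of radius $1/2$. Let
$(p,t)\in M\times\Omega$ have leading sites $c_1,\ldots,c_m$. Its
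\emph{label} consists of
\begin{itemize}
\item the first ball of the cover that contains $p$;
\item the colors $\kappa_j=\kappa(c_j)$, for $1\leq j\leq m$;
\item the points $a_j\in\sigma\Z^m$ obtained by rounding down the
coordinates of $\psi_{c_j}(p)$, for $1\leq j\leq m$.
\end{itemize}
The label records the colors of the leading sites, not the sites
themselves. Since $m=3n$ and $1/\sigma\leq Cn^6$, the number of labels
is at most
\begin{equation}\label{eq:labels}
 N\bigl(\chi\,(4/\sigma+2)^m\bigr)^m\leq Nn^{Cn^2}.
\end{equation}

\paragraph{The translation.}
Given these sites and points $a_j$, and given $z\in\bigcap_jB_{c_j}$,
let $\alpha(z)$ be the parameter whose block $(j,\kappa_j)$ is
\[
 \Bigl(K\bigl(|a_j|^2-|\psi_{c_j}(z)|^2\bigr),\
       2K\bigl(\psi_{c_j}(z)-a_j\bigr)\Bigr)
 \qquad(1\leq j\leq m),
\]
and whose other blocks vanish. Expanding the squares shows that, for
$c=c_j$,
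\begin{equation}\label{eq:correction}
 h_c(x,t+\alpha(z))-K|\psi_c(x)-a_j|^2
 =h_c(x,t)-K|\psi_c(x)-\psi_c(z)|^2.
\end{equation}
So a correction centered at $z$ amounts to a correction fixed by the
label, together with a translation of the parameter. Define
\[
 s(p,t)=t+\alpha(p).
\]
Every coordinate of $\alpha(p)$ has absolute value at most
$5Km\sigma=\delta$. The label determines the $m(m+1)$ coordinates that
can be nonzero. Hence, for a fixed label, all values of $s$ lie in a box
of volume
\begin{equation}\label{eq:box}
 3^{m(m+1)}\vol\Omega.
\end{equation}

Call $(p,t)$ a \emph{critical pair} if $t\in T$ and $p$ is a critical
point of $f(\cdot,t)$.

\begin{lemma}[Injectivity]\label{lem:injective}
The map $s$ is injective on the set of critical pairs with a given
label.
\end{lemma}

\begin{proof}
Let $(p,t)$ and $(p',t')$ be critical pairs with the same label and with
$s(p,t)=s(p',t')$. Write $c_j$ and $c_j'$ for their leading sites. If
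$p=p'$, then $c_j=c_j'$ for all $j$ by \eqref{eq:leading} and
Lemma~\ref{lem:color}. The two translations then agree, so $t=t'$.

Now suppose that $u=|pp'|>0$. The label gives $u\leq1$. We will show that
$f(p',t')<f(p,t)$. The hypotheses are symmetric in the two pairs, so
this is a contradiction.

\paragraph{Freezing the Gibbs weights.}
Put $\pi_c=q_c(p,t)$, let $\pi^j=(\pi_c)_{c\in S_j}$, and define
\[
 g(x)=\sum_{j=1}^m\Bigl(\sum_{c\in S_j}\pi_c\varphi_c(x,t)
                        -bH(\pi^j)\Bigr).
\]
By Lemma~\ref{lem:soft} and \eqref{eq:phi}, we have $g(p)=f(p,t)$,
$dg(p)=0$, and $\Hess g\preceq4m$. Integrating along a shortest geodesic
gives $g(p')\leq f(p,t)+2mu^2$.

The parameters $t$ and $t'$ differ only in the blocks $(j,\kappa_j)$.
Among the sites of level $j$ and color $\kappa_j$, only $c_j'$ has a
ball containing $p'$. Applying \eqref{eq:gibbs} at $(p',t')$ with the
vectors $\pi^j$, we obtain
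\begin{equation}\label{eq:compare}
 f(p',t')\leq f(p,t)+2mu^2+\sum_{j=1}^m\pi_{c_j'}e_j,
 \qquad e_j=\varphi_{c_j'}(p',t')-\varphi_{c_j'}(p',t).
\end{equation}

\paragraph{The individual levels.}
If $c_j\neq c_j'$, then \eqref{eq:h} and Lemma~\ref{lem:color} give
$e_j\leq r_{c_j'}^2\leq u^2$.

Suppose that $c_j=c_j'=c$. The left side of \eqref{eq:correction} is the
same function of $x$ for $(z,t)=(p,t)$ and for $(z,t)=(p',t')$.
Comparing the right sides at $x=p'$ gives
\[
 h_c(p',t')=h_c(p',t)-K|\psi_c(p')-\psi_c(p)|^2.
\]
By \eqref{eq:leading} and \eqref{eq:h}, both values of $h_c$ are less
than $1/4$, where $\eta$ is the identity. Therefore
\begin{equation}\label{eq:gain}
 e_j=-K|\Psi_c(p')-\Psi_c(p)|^2\leq0.
\end{equation}

Finally, let $j$ be the level that Proposition~\ref{prop:charts}(3)
assigns to $p$ and $p'$. Since $r_j(p),r_j(p')\geq\eps u/10$,
Lemma~\ref{lem:color} forces $c_j=c_j'$. For this level,
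\eqref{eq:gain}, Proposition~\ref{prop:charts}(3), and
Lemma~\ref{lem:weight} give
\[
 \pi_{c_j'}e_j\leq-\frac{K\eps^2u^2}{4(n+2)}=-8mu^2.
\]
Substituting in \eqref{eq:compare}, we find
$f(p',t')-f(p,t)\leq(2m+m-8m)u^2<0$.
\end{proof}

Near a nondegenerate critical pair $(p_0,t_0)$, the critical points form
a smooth graph $t\mapsto(p(t),t)$. Keeping the sites $c_j$ and the
points $a_j$ of $(p_0,t_0)$ fixed, we get a smooth map
\begin{equation}\label{eq:local}
 t\longmapsto t+\alpha(p(t)).
\end{equation}

\begin{lemma}[The Hessian estimate]\label{lem:jacobian}
For almost every $t\in\Omega$ the function $f(\cdot,t)$ is Morse. For
every nondegenerate critical pair $(p_0,t_0)$, the Jacobian determinant
of \eqref{eq:local} at $t_0$ has absolute value at least one.
\end{lemma}

\begin{proof}
First let $(p,t)\in M\times\Omega$ be arbitrary, with leading sites
$c_j$. Let $L$ be the derivative of $\nabla_xf(p,t)\in T_pM$ with
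respect to $t$. We compute the endomorphism $Q=L\circ d_p\alpha$ of
$T_pM$.

Let $v\in T_pM$. Differentiating \eqref{eq:correction} in $z$ shows that
the derivative of $h_{c_j}(x,t)$ in the parameter direction
$d_p\alpha(v)$ is
$2K\langle\psi_{c_j}(x)-\psi_{c_j}(p),d_p\psi_{c_j}(v)\rangle$.
Near $p$, no other local function depends on the block $(j,\kappa_j)$,
and $\varphi_{c_j}=r_{c_j}^2h_{c_j}$. So for $x$ near $p$, the
derivative of $f(x,t)$ in this parameter direction is
\[
 2K\sum_jq_{c_j}(x,t)\,
 \bigl\langle\Psi_{c_j}(x)-\Psi_{c_j}(p),\,d_p\Psi_{c_j}(v)\bigr\rangle.
\]
The inner products vanish at $x=p$. Differentiating in $x$ therefore
gives
\[
 \langle Qv,w\rangle=2K\sum_jq_{c_j}(p,t)\,
 \langle d_p\Psi_{c_j}(v),d_p\Psi_{c_j}(w)\rangle.
\]
By Proposition~\ref{prop:charts}(2), $Q$ is positive definite. Thus $L$
is surjective at every point of $M\times\Omega$. The first assertion now
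follows from the parametric transversality theorem.

Now let $(p,t)=(p_0,t_0)$, and put $A=\Hess f(p_0,t_0)$. As $t_0\in T$,
the term $j=m$ alone gives
\[
 Q\succeq\frac{K}{2(n+2)}\geq8m.
\]
The derivative of $p(t)$ at $t_0$ is $-A^{-1}L$. By the identity
$\det(I-XY)=\det(I-YX)$, the Jacobian determinant of \eqref{eq:local} is
\[
 \det(I-d_p\alpha\,A^{-1}L)=\det(I-A^{-1}Q)=\frac{\det(A-Q)}{\det A}.
\]
By \eqref{eq:hess}, every eigenvalue $\lambda$ of $A$ is at most $4m$,
and so $|\lambda|\leq8m-\lambda$. Since $Q-A\succeq8m-A\succ0$,
\[
 |\det A|\leq\det(8m-A)\leq\det(Q-A).\qedhere
\]
\end{proof}

\subsection{Proof of the Morse bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a label, and let $Z$ be the Borel set of nondegenerate critical
pairs with this label. Partition $Z$ into countably many Borel sets
$Z_k$, each having constant leading sites and lying on one smooth graph
$t\mapsto(p(t),t)$. Let $E_k\subseteq T$ be the projection of $Z_k$.

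On $E_k$, the map $t\mapsto s(p(t),t)$ agrees with the smooth map
\eqref{eq:local}. It is injective there by Lemma~\ref{lem:injective}.
The area formula and Lemma~\ref{lem:jacobian} give
$\vol E_k\leq\vol s(Z_k)$. The sets $s(Z_k)$ are pairwise disjoint,
again by Lemma~\ref{lem:injective}. Hence \eqref{eq:box} yields
\[
 \int_T\#\{p:(p,t)\in Z\}\,dt=\sum_k\vol E_k
 \leq3^{m(m+1)}\vol\Omega\leq2\cdot3^{m(m+1)}\vol T.
\]
Sum over the labels and use \eqref{eq:labels}. The average over $t\in T$
of the number of nondegenerate critical points of $f(\cdot,t)$ is then
at most $Nn^{Cn^2}$. Almost every $f(\cdot,t)$ is Morse, so one of them
is a Morse function with at most this many critical points.
\end{proof}

\section{Geometric applications}\label{sec:apps}

\subsection{Betti numbers and handles}

\begin{proof}[Proof of Corollary~\ref{cor:diam}]
The balls of radius $1/2$ about a maximal $1/2$-separated set cover $M$.
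By the Bishop--Gromov inequality, their number is at most
\[
 \frac{\int_0^D\sinh^{n-1}s\,ds}{\int_0^{1/4}\sinh^{n-1}s\,ds}
 \leq n4^ne^{(n-1)D}
\]
when $D\geq1/4$, and is one otherwise. Apply Theorem~\ref{thm:main}.
A Morse function gives a handle decomposition, and a homotopy equivalent
CW complex, with one handle or cell for each critical
point~\cite{Milnor}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nonneg}]
If $M$ is closed, rescale it to have diameter less than $1/2$, and apply
Theorem~\ref{thm:main} with $N=1$.

Otherwise the soul theorem~\cite{CG} says that $M$ is diffeomorphic to a
vector bundle over a closed manifold $\Sigma$ of smaller dimension with
$\sec\geq0$. Choose a Morse function $g$ on $\Sigma$ with at most
$n^{Cn^2}$ critical points; this is trivial if $\dim\Sigma\leq1$. The
function $(x,v)\mapsto g(x)+|v|^2$ on the bundle is proper, bounded
below, and Morse. Its critical points are those of $g$. The bound on the
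Betti numbers follows from the Morse inequalities.
\end{proof}

\subsection{Euclidean distortion}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Rescale so that $\diam M=1$, and take the charts and sites of
Sections~\ref{sec:charts} and~\ref{sec:function}. For $c\in S_j$ put
\[
 \theta_c(x)=\max\{0,1-|xc|/r_c\},\qquad
 w_j=(\theta_c^n)_{c\in S_j},\qquad
 \omega_c=\theta_c^n/|w_j|.
\]
By \eqref{eq:dense} we have $|w_j|\geq(8/9)^n$, and
$\sum_{c\in S_j}\omega_c^2=1$. Define
\[
 \Phi_c(x)=\omega_c(x)\,\bigl(r_c,\Psi_c(x)\bigr)\in\R^{m+1},
\]
with $\Phi_c=0$ outside $B_c$. Let $\Phi$ be the direct sum of these
maps over the sites of all levels.

\paragraph{The upper bound.}
If $c\in S_j$ and $x\in B_c$, then $0.9\,r_c\leq r_j(x)\leq1.1\,r_c$.
By Lemma~\ref{lem:comparison}(3), $x$ lies in at most $C^n$ balls of
level $j$. Along a unit-speed geodesic, H\"older's inequality gives,
almost everywhere,
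\[
 |w_j'|^2\leq\frac{Cn^2}{r_j^2}\sum_{c\in S_j}\theta_c^{2n-2}
 \leq\frac{Cn^2}{r_j^2}|w_j|^{2-2/n}
 \leq\frac{Cn^2}{r_j^2}|w_j|^2.
\]
So the unit vector $(\omega_c)_{c\in S_j}$ has speed at most $Cn/r_j$.
We also have $|\Psi_c|\leq2\sqrt m\,r_c$ and $|d\Psi_c|\leq2\sqrt m$.
Thus each level contributes a $Cn^{3/2}$-Lipschitz map, and $\Phi$ is
$Cn^2$-Lipschitz.

\paragraph{The lower bound.}
Let $u=|xx'|>0$, and take the level $j$ from
Proposition~\ref{prop:charts}(3). Let $c\in S_j$ with $x\in B_c$, and
put $\Delta_c=|\Phi_c(x)-\Phi_c(x')|$. If $x'\notin B_c$, then
$\Delta_c\geq\omega_c(x)r_c\geq\omega_c(x)\eps u/11$. If $x'\in B_c$,
then
\begin{align*}
 \omega_c(x)\frac{\eps u}{2}
 &\leq\omega_c(x)|\Psi_c(x)-\Psi_c(x')|\\
 &\leq|\omega_c(x)\Psi_c(x)-\omega_c(x')\Psi_c(x')|
      +2\sqrt m\,r_c|\omega_c(x)-\omega_c(x')|
 \leq3\sqrt m\,\Delta_c.
\end{align*}
In both cases $\Delta_c\geq\omega_c(x)\eps u/(6\sqrt m)$. Summing the
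squares over $c$ gives
\[
 |\Phi(x)-\Phi(x')|\geq\frac{\eps u}{6\sqrt m}\geq\frac{u}{Cn^{3/2}}.
\]
The distortion of $\Phi$ is therefore at most $Cn^{7/2}$.
\end{proof}

\end{document}
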